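\documentclass[12pt]{amsart}
\usepackage[margin=2.9cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Conj}[Thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{Rem}[Thm]{Remark}
\newtheorem*{Str}{Strategy}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\ff}{\mathfrak{f}}
\DeclareMathOperator{\rk}{rk}

\title[On $b_2$ of fibered hyperk\"ahler manifolds]{On the second Betti number of hyperk\"ahler manifolds with a fiber space structure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
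A hyperk\"ahler manifold of dimension $2n$ with a fiber space structure is shown to satisfy $b_2=O(n^2\log\log n)$. If the base is smooth, then $b_2\le 8n+14$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The Morrison--Kawamata cone conjecture is closely tied to boundedness of fibered $K$-trivial varieties. F.~Xu \cite{Xu25} used such boundedness to show that a klt Calabi--Yau pair of dimension $3$ has finitely many fiber space structures up to automorphism. Assuming good minimal models, he later obtained both boundedness and the cone conjecture for rationally connected pairs \cite{Xu26}.

For hyperk\"ahler manifolds the qualitative picture is now well understood. The cone conjecture is treated in \cite{Mar11, AV17}, and those with a fiber space structure form finitely many deformation classes in each dimension \cite{EFGMS25}. The quantitative picture is much less clear. Its most basic invariant is the second Betti number, which controls both the dimension of the nef cone and the number of moduli. The known values are $7$, $8$, $22$, $23$ and $24$, and bounding $b_2$ is a long-standing problem.

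We approach this problem through fiber space structures. They are expected to exist, after deformation, whenever $b_2\geq 5$, because of the following conjecture.

\begin{Conj}\label{conj}
Every nef line bundle on a projective hyperk\"ahler manifold is semiample.
\end{Conj}

\begin{Rem}
A proof of a more general statement has been announced by OpenAI; see the discussion in \cite[Section 1.3]{Xu26}. We use Conjecture \ref{conj} only in Corollary \ref{cor all}.
\end{Rem}

Let us recall the earlier bounds. Guan \cite{Gua01} proved $b_2\le 23$ in dimension $4$. In arbitrary dimension, Kim and Laza \cite{KL20} derived a linear bound from a conjecture on the Looijenga--Lunts--Verbitsky decomposition. Beckmann and Song \cite{BS22} obtained a bound in terms of the Riemann--Roch polynomial, under an assumption on its coefficients. The finiteness theorem of \cite{EFGMS25} bounds $b_2$ in each dimension for fibered manifolds. K.~Xu \cite{KXu26} recently bounded the numbers $h^{p,1}$ of all projective manifolds with numerically trivial canonical class in terms of the dimension. To our knowledge, no polynomial bound for $b_2$ has been proved, even for manifolds fibered over $\PP^n$.

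Let $N(n)$ be the largest integer whose Euler function is at most $2n$. It is classical that $N(n)=O(n\log\log n)$.

\begin{Thm}\label{thm main}
Let $X$ be a hyperk\"ahler manifold of dimension $2n$, and let $f\colon X\to B$ be a fiber space structure with $\dim B>0$.

(1) If $B$ is smooth, then
\[
b_2(X)\le 8n+14 .
\]

(2) With no assumption on the singularities of $B$,
\[
b_2(X)\le 2n^2+48\,nN(n)+4 .
\]
\end{Thm}

\begin{Rem}
The bound in (1) is attained by K3 surfaces. In dimension $4$ it is weaker than Guan's. In dimensions $6$, $8$ and $10$ it gives $38$, $46$ and $54$. The base is smooth in every known example and is expected always to be so.
\end{Rem}

\begin{Cor}\label{cor all}
Assume Conjecture \ref{conj} in dimension $2n$. Then every hyperk\"ahler manifold of dimension $2n$ satisfies $b_2\le 2n^2+48\,nN(n)+4$.
\end{Cor}

The main input is a bound on the degenerate fibers. For a prime divisor $Z\subset B$, let $\gamma_Z$ be the monodromy around $Z$ on the first cohomology of a smooth fiber. Define the \emph{conductor} of $f$ by
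\[
\ff=\sum_Z c_Z\,Z,\qquad c_Z=\rk(\gamma_Z-1).
\]

\begin{Thm}\label{thm conductor}
Let $X$ be a projective hyperk\"ahler manifold, and let $f\colon X\to B$ be a fiber space structure with $\dim B>0$. Then $-12K_B-\ff$ is nef. In particular, $\deg \ff\le 12(n+1)$ if $B=\PP^n$.
\end{Thm}

\begin{Rem}
This extends the fact that an elliptic K3 surface has at most $24$ singular fibers. No section is assumed, multiple fibers are allowed, and the polarization of the fibers may have any type.
\end{Rem}

\begin{Rem}
Our results concern the hyperk\"ahler factors of the Beauville--Bogomolov decomposition. We do not prove the cone conjecture, or finiteness of fiber space structures, for strict Calabi--Yau varieties. We also do not know whether $b_2$ is bounded independently of $n$.
\end{Rem}

\begin{Str}
After a deformation, $X$ is projective of Picard number $2$. Its transcendental Hodge structure is then irreducible of rank $b_2-2$. This Hodge structure embeds into the first cohomology of the local system $R^1f_*\Q$ on any curve in the smooth locus of $f$. We estimate the image on a rational curve of small degree, as in the classical rank bounds for elliptic surfaces.

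The symplectic form identifies $T_B$ with an extension of the Hodge bundle. It follows that each degenerate fiber in codimension one is of one of two kinds. Those with non-unipotent monodromy contribute at least $1/6$ to the degree of $-K_B$. Those with unipotent monodromy are counted by the mean value of the logarithm of the theta function. To handle arbitrary polarizations we use Zarhin's trick, arranged so that the resulting rank $8$ lattice is $\Z^8$ rather than $E_8$. This preserves the constant $12$.

If $B=\PP^n$, an Euler characteristic computation on a line finishes the proof. If $B$ is singular, we cannot control how often a rational curve meets the singular locus. We then replace the Euler characteristic by the degree of the image of a Higgs field. This degree comes from a nef line bundle on an alteration of $B$, so it can be bounded using only information in codimension one.
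\end{Str}

\section{Preliminaries}

The ground field is $\C$. A \emph{hyperk\"ahler manifold} is a simply connected compact K\"ahler manifold $X$ such that $H^0(X,\Omega^2_X)$ is spanned by a symplectic form $\sigma$. We write $q$ for its Beauville--Bogomolov form. A \emph{fiber space structure} is a surjective morphism with connected fibers onto a normal projective variety of smaller dimension. From now on the base always has positive dimension.

\subsection{Fiber space structures of hyperk\"ahler manifolds}

\begin{Thm}\label{thm known}
Let $f\colon X\to B$ be a fiber space structure of a projective hyperk\"ahler manifold of dimension $2n$.

(1) (\cite{Mat99}) The smooth fibers are Lagrangian abelian varieties. The base is $\Q$-factorial and klt, of dimension $n$ and Picard number $1$, and $-K_B$ is ample.

(2) (\cite{Hwa08}) If $B$ is smooth, then $B\simeq\PP^n$.

(3) (\cite{Bak22}) The period map of the smooth fibers is constant or generically finite.
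\end{Thm}

\begin{Lem}\label{lem deform}
Let $f\colon X\to B$ be a fiber space structure of a hyperk\"ahler manifold with $b_2\ge5$. Then $X$ has a projective deformation of Picard number $2$ with a fiber space structure. If $B$ is smooth, the new base can be taken smooth.
\end{Lem}

\begin{proof}
Let $L$ be the pullback of an ample line bundle on $B$. By \cite{Mat16}, $f$ extends to a family of fiber space structures over the hypersurface $\operatorname{Def}(X,L)$ of the Kuranishi space, and the bases form a flat family. In particular, smoothness of the base persists near the origin.

By the local Torelli theorem, $\operatorname{Def}(X,L)$ is an open subset of the period quadric in $\PP(L^\perp)$. Choose a rational class $H$ close to a K\"ahler class. Then $q(H)>0$, $q(H,L)\ne0$, and $H^\perp$ meets $\operatorname{Def}(X,L)$ near the origin. The space $\langle L,H\rangle^\perp$ is nondegenerate of dimension at least $3$. Hence at a very general point of the intersection the rational N\'eron--Severi group is $\langle L,H\rangle$. The corresponding manifold is projective by \cite{Huy99}.
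\end{proof}

\subsection{Degenerations of Hodge structures}

We use the following standard facts; see \cite{Sch73, Zuc79, Pet84, SZ85, PS08}. For a polarized integral variation $V$ of weight one, with types $(1,0)$ and $(0,1)$, write $\cV$ for the flat bundle and $E=F^1\cV$. The polarization identifies $\cV/E$ with $E^*$.

\medskip
\noindent\textbf{(H1)} Consider an admissible variation of mixed Hodge structure on the complement of a simple normal crossing divisor, with unipotent local monodromy. The Hodge and weight filtrations extend to the canonical extension, with locally free bigraded pieces, compatibly with pullback. We denote these extensions by a bar. The Higgs field $\operatorname{gr}_F\nabla$ has logarithmic poles. Up to a scalar, its residues are induced by the logarithms of the monodromies. In weight one, $\bar E$ is nef when the base is projective \cite{Kaw81}, and its local sections have Hodge norm of at most logarithmic growth.

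\medskip
\noindent\textbf{(H2)} Let $C$ be a smooth projective curve and $j\colon C^\circ\hookrightarrow C$ the complement of a finite set $S$. The cohomology groups of admissible variations on $C^\circ$ carry mixed Hodge structures, compatibly with long exact sequences. In the unipotent case, their Hodge graded pieces are computed by the logarithmic Higgs complexes. In particular, in weight one,
\[
\operatorname{gr}^1_FH^1(C^\circ,V)=\mathbb H^1\bigl(C,\ \bar E\to \bar E^*\otimes\Omega_C(\log S)\bigr).
\]
With no assumption on the monodromy, $W_2H^1(C^\circ,V)=H^1(C,j_*V)$.

\medskip
\noindent\textbf{(H3)} Let $V$ have weight one on a punctured disc with coordinate $z$ and monodromy $\gamma$. Let $\cV^{>-1}$ be the logarithmic extension whose residue has eigenvalues in $(-1,0]$, and let $E^{>-1}$ be the subbundle extending $E$. A holomorphic section of $E$ lies in $E^{>-1}$ if and only if its Hodge norm is square integrable. Equivalently, the norm is $O(|z|^{-1+\epsilon})$ for some $\epsilon>0$.

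The generalized kernel of the residue is identified with the generalized $1$-eigenspace $V_1$ of $\gamma$. It carries a polarized limit mixed Hodge structure, and $F^1V_1$ is its intersection with the fiber of $E^{>-1}$.

Write $2u=\rk V-\dim V_1$. Up to powers of $\log|z|$, a generator of $\det E^{>-1}$ has norm $|z|^{-a}$. Here $a=a_1+\dots+a_u$, where $0<a_i<1$ and $e^{2\pi\sqrt{-1}a_i}$ is an eigenvalue of $\gamma$. On a projective curve as in (H2), the Chern form $c_1$ of the Hodge metric on $\det E$ is semipositive and integrable, and
\begin{equation}\label{eq degree}
\deg E^{>-1}=\lambda(V)+\sum_{p\in S}a(p),\qquad \lambda(V):=\int_{C^\circ}c_1 .
\end{equation}

\subsection{Cohomology relative to a fiber}\label{subsec relative}

For the rest of the paper, except in Section \ref{sec theta} and where stated otherwise, $X$ is a projective hyperk\"ahler manifold of dimension $2n$ and $f\colon X\to B$ is a fiber space structure. Let $U\subset B_{\rm reg}$ be the open set over which $f$ is smooth, and put $V=R^1f_*\Q|_U$.

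Since the fibers are Lagrangian, contraction with $\sigma$ gives an isomorphism
\[
\iota\colon T_U\longrightarrow E,\qquad \iota(v)=\sigma(\tilde v,-)|_{X_b},
\]
where $\tilde v$ is any local lift of $v\in T_{U,b}$.

Let $T\subset H^2(X,\Q)$ be the orthogonal complement of the N\'eron--Severi group. It is an irreducible Hodge structure whose complexification contains $\sigma$. It therefore restricts to zero on the smooth fibers. Let $\widetilde V_b$ be the preimage of $T$ in $H^2(X,X_b;\Q)$. As $H^1(X,\Q)=0$, we obtain an exact sequence
\begin{equation}\label{eq extension}
0\longrightarrow V\longrightarrow \widetilde V\longrightarrow T\longrightarrow 0
\end{equation}
of variations of mixed Hodge structure on $U$, in which $T$ is constant. They are of geometric origin, hence admissible.

\begin{Lem}\label{lem relative}
(1) The section $\iota\in\Gamma(U,\cV\otimes\Omega_U)$ is $\nabla$-closed.

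(2) Let $C^\circ\to U$ be a nonconstant morphism from a smooth connected curve. Then the connecting map $\delta\colon T\to H^1(C^\circ,V)$ is injective.

(3) Let $N$ be the logarithm of the unipotent part of a local monodromy on such a curve. Then $N\widetilde V=NV$.
\end{Lem}

\begin{proof}
(1) The form $\sigma$ vanishes on $X_b$, so it defines a section $\tilde\sigma$ of $F^2\widetilde\cV$. This is the only lift of $\sigma$ to $F^2$, because $F^2\cV=0$. Let $\Gamma_b$ be a flat family of $2$-chains with boundary in $X_b$. By Stokes' theorem, the derivative of $\int_{\Gamma_b}\sigma$ in the direction $v$ is $\int_{\partial\Gamma_b}\iota(v)$. Thus $\iota=\nabla\tilde\sigma$, which is closed.

(2) The kernel of $\delta$ is a sub-Hodge structure of $T$. If it is nonzero, then $H^0(C^\circ,\widetilde V)\to T$ is surjective. By strictness, $\sigma$ lifts to a flat section lying in $F^2$. This section must be $\tilde\sigma$. But $\nabla_v\tilde\sigma=\iota(v)\neq0$ for every nonzero tangent vector $v$, a contradiction.

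(3) Let $M$ be the relative monodromy filtration. The monodromy acts trivially on $T$, which has weight $2$, so $\widetilde V=V+M_2$. Moreover $NM_2\subset M_0\cap V=NV$.
\end{proof}

\section{Degenerate fibers in codimension one}

Here we determine the local monodromy around a prime divisor of $B$ and compare $-K_B$ with the degree of the Hodge bundle. The outcome is Corollary \ref{cor degree}. These local facts are essentially contained in the work of Matsushita \cite{Mat05} and Hwang--Oguiso \cite{HO09}. We give a direct proof in the form that we need.

Fix a prime divisor $Z\subset B$. Near a general point of $Z$, choose coordinates $z,w_1,\dots,w_{n-1}$ on a small polydisc, with $Z=\{z=0\}$ and $\{z\ne0\}\subset U$. Put
\[
s_0=\iota(\partial_z),\qquad s_j=\iota(\partial_{w_j})\quad(1\le j\le n-1).
\]

\begin{Lem}\label{lem basis}
There is a constant $A$ such that $|c_i|\le A\|e\|$ for every vector $e=\sum c_is_i$ of $E$ over a smaller polydisc. On each disc $\{w={\rm const}\}$, the sections $s_0,\dots,s_{n-1}$ form a basis of $E^{>-1}$.
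\end{Lem}

\begin{proof}
Fix a K\"ahler form $\omega$ on $X$ in the polarizing class. Up to a constant, the Hodge norm of a holomorphic $1$-form on $X_b$ is its $L^2$ norm for $\omega$.

Let $\xi_0,\dots,\xi_{n-1}$ be the Hamiltonian vector fields of the coordinate functions. They are tangent to the fibers and holomorphic on the whole preimage of the polydisc. As $f$ is proper, they are bounded over a smaller polydisc. The function $e(\xi_i)$ on $X_b$ is the constant $\pm c_i$. Since the volume of $X_b$ is independent of $b$, integrating $|e(\xi_i)|^2$ gives the first assertion.

Next let $D$ be a disc transverse to $Z$, with tangent field $v$. The integral of $\|\iota(v)\|^2$ over $D$ is a constant multiple of
\[
\int_{f^{-1}(D\setminus Z)}\sigma\wedge\bar\sigma\wedge\omega^{n-1},
\]
which is finite. Hence $\iota(v)|_D$ lies in $E^{>-1}$. Apply this to all integral discs of $\partial_z$ and of $\partial_z+\partial_{w_j}$. It follows that every $s_i$ is a holomorphic section of the extension $\cV^{>-1}$ on the polydisc.

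Conversely, a section $\sum c_is_i$ of $E^{>-1}$ on a disc has $c_i=O(|z|^{-1+\epsilon})$ by the first assertion. So the $c_i$ are holomorphic.
\end{proof}

\begin{Prop}\label{prop local}
Exactly one of the following holds, where $a$ is as in (H3).

(a) $\gamma_Z=1$. Then $c_Z=0$ and $a=0$.

(b) $\gamma_Z$ is unipotent and $c_Z=1$. Then $a=0$.

(c) $\dim V_1=2n-2$ and $\gamma_Z$ is the identity on $V_1$. Then $c_Z=2$ and $a\ge 1/6$.
\end{Prop}

\begin{proof}
By Lemma \ref{lem relative}(1),
\[
\nabla_{\partial_z}s_j=\nabla_{\partial_{w_j}}s_0\in\cV^{>-1}\qquad(j\ge1).
\]
So the residue kills the value of $s_j$ at $z=0$. These $n-1$ values are independent by Lemma \ref{lem basis}, and therefore
\[
\dim (F^1V_1\cap\ker N)\ge n-1 .
\]

Write $\dim V_1=2n-2u$ and $r=\rk N|_{V_1}$. In a limit mixed Hodge structure of weight one, $F^1$ has half the dimension, and $N$ maps it onto the image of $N$. The left side above is thus $n-u-r$. Hence $u+r\le1$, which gives the three cases.

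If $u=1$, the eigenvalues different from $1$ are roots of unity of degree at most $2$ over $\Q$. Their order is $2$, $3$, $4$ or $6$, so $a\ge1/6$.
\end{proof}

A \emph{general complete intersection curve} is a general intersection of $n-1$ very ample divisors on $B$. It lies in $B_{\rm reg}$ and meets $B\setminus U$ transversally, at general points of divisors.

\begin{Cor}\label{cor degree}
Let $C$ be a general complete intersection curve. If it has $m_c$ points of type (c), then
\[
-K_B\cdot C\ \ge\ \lambda(V|_C)+\frac{m_c}{6}.
\]
\end{Cor}

\begin{proof}
By Lemma \ref{lem basis}, $\iota$ extends to an isomorphism $T_B|_C\simeq E^{>-1}$. Now use \eqref{eq degree} and Proposition \ref{prop local}.
\end{proof}

\section{Counting unipotent degenerations}\label{sec theta}

This section concerns arbitrary families of abelian varieties over a curve. Its goal is Proposition \ref{prop twelve}. We fix a polarized integral variation $V$ of weight one on $C^\circ=C\setminus S$.

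\subsection{Principal polarizations}

Suppose that $V$ has rank $2g$ and that the polarization is principal. At a point $p\in S$ with unipotent monodromy, the period matrix in a suitable symplectic basis is
\[
\tau(z)=\frac{\log z}{2\pi\sqrt{-1}}\,Q_p+\tau_0(z).
\]
Here $Q_p$ is an integral positive semidefinite matrix, $\tau_0$ is holomorphic at $0$, and $\operatorname{Im}\tau_0(0)$ is positive definite on $\ker Q_p$. Write $Q[x]=x^tQx$, and set
\[
I(Q)=\int_{[0,1]^g}\min_{k\in\Z^g}Q[k+x]\,dx .
\]
This number is invariant under $GL_g(\Z)$. For $Q[x]=m(x_1^2+\dots+x_r^2)$ it equals $mr/12$.

The next inequality is the function field form of a known lower bound for the Faltings height, which goes back to Deligne and Bost; see \cite{Aut06, dJS22}.

\begin{Lem}\label{lem theta}
We have $\lambda(V)\ge\sum_pI(Q_p)$, where $p$ runs over the points of $S$ with unipotent monodromy.
\end{Lem}

\begin{proof}
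For $x,y\in\mathbb R^g$ and $\tau$ in the Siegel space, put $Y=\operatorname{Im}\tau$ and
\[
\theta_{x,y}(\tau)=\sum_{k\in\Z^g}\exp\bigl(\pi\sqrt{-1}\,\tau[k+x]+2\pi\sqrt{-1}\,(k+x)^ty\bigr).
\]
Define
\[
\phi(\tau)=2\int_{[0,1]^{2g}}\log|\theta_{x,y}(\tau)|^2\,dx\,dy+\log\det Y .
\]
The function $(\det Y)^{1/4}|\theta_{x,y}(\tau)|$ is the usual norm $\|\theta\|$ of the theta function at the point $\tau x+y$. So $\phi$ is four times the mean of $\log\|\theta\|$. It is finite and depends only on the principally polarized abelian variety. The mean of $\|\theta\|^2$ is $2^{-g/2}$, so $\phi$ is bounded above by Jensen's inequality.

The first term of $\phi$ is plurisubharmonic in $\tau$. Normalize $dd^c$ by $dd^c\log|z|^2=\delta_0$. Then $c_1=-dd^c\log\det Y$, and on $C^\circ$ we get
\[
dd^c\phi+c_1\ge0 .
\]

Let $p$ be a unipotent point and put $\ell=-\log|z|$. Near $p$ we have $2\pi Y\ge(\ell-\ell_0)Q_p+\epsilon\cdot{\rm Id}$ for some constants $\ell_0,\epsilon>0$. By the Jensen inequality and the Parseval identity,
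\[
\int_{[0,1]^g}\log|\theta_{x,y}|^2\,dy\le\log\sum_ke^{-2\pi Y[k+x]}\le-\ell\min_kQ_p[k+x]+O(1),
\]
uniformly in $x$. Since $\log\det Y=O(\log\ell)$, it follows that
\begin{equation}\label{eq lelong}
\phi\le I(Q_p)\log|z|^2+O(\log\ell).
\end{equation}

Choose a smooth probability measure $\mu$ on $C$, and solve $dd^c\chi=c_1-\lambda(V)\mu$. The function $\chi$ is quasi-subharmonic, hence bounded above. Thus $\phi+\chi$ is bounded above and satisfies $dd^c(\phi+\chi)+\lambda(V)\mu\ge0$ on $C^\circ$. It extends across $S$, and the left side becomes a positive measure on $C$ of total mass $\lambda(V)$. By \eqref{eq lelong}, its mass at $p$ is at least $I(Q_p)$.
\end{proof}

\subsection{Arbitrary polarizations}

We now use Zarhin's trick \cite{Zar85}, which is also applied to fibered $K$-trivial varieties in \cite{EFGMS25}. We need to know its exact effect on the matrices $Q_p$.

\begin{Prop}\label{prop twelve}
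Let the polarization of $V$ have any type. Let $m_b$ be the number of points of $S$ whose monodromy $\gamma$ is unipotent with $\rk(\gamma-1)=1$. Then $m_b\le12\,\lambda(V)$.
\end{Prop}

\begin{proof}
\textbf{Step 1: a principal polarization on $V^{\oplus 8}$.}
Let $\psi$ be the polarization. Among the monodromy invariant lattices on which $\psi$ is integral, choose a maximal one $\Lambda$. Let $\Lambda^\vee$ be the dual lattice, and let $d$ be the exponent of $\Lambda^\vee/\Lambda$. If $p^2\mid d$ for a prime $p$, then $\Lambda+(d/p)\Lambda^\vee$ is a strictly larger invariant integral lattice. So $d$ is squarefree.

By the four squares theorem, there is $\alpha\in M_4(\Z)$ with $\alpha^t\alpha=(d-1){\rm Id}$. Put
\[
\widehat\Lambda=\{(x,y)\in(\Lambda^\vee)^4\oplus(\Lambda^\vee)^4:\ y-\alpha x\in\Lambda^4\}.
\]
The form $\psi^{\oplus8}$ is integral on $\widehat\Lambda$, because
\[
\psi^{\oplus8}\bigl((x,\alpha x),(x',\alpha x')\bigr)=d\,\psi^{\oplus4}(x,x')\in\Z.
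\]
As $[\widehat\Lambda:\Lambda^8]=[\Lambda^\vee:\Lambda]^4$, the form is unimodular. We obtain a principally polarized variation with Hodge degree $8\lambda(V)$.

\medskip
\textbf{Step 2: its degenerations.}
Consider one of the $m_b$ points. Let $v\in\Lambda$ be a primitive vector spanning the image of $\gamma-1$, and write $\psi(v,\Lambda)=e\Z$ with $e>0$. Then $\Lambda^\vee\cap\Q v=\Z v/e$, so $e\mid d$. Since $\gamma$ preserves $\Lambda$,
\[
(\gamma-1)x=\pm\frac me\,\psi(v,x)\,v
\]
for a positive integer $m$.

The lattice of vanishing cycles of $\widehat\Lambda$ is
\[
P=\widehat\Lambda\cap(\Q v)^8=\{(x,y)\,v/e:\ x,y\in\Z^4,\ y\equiv\alpha x \bmod e\}.
\]
Modulo its kernel, the form $Q_p$ of $\widehat\Lambda$ is a positive definite form on $\widehat\Lambda/P^\perp=P^*$. By the formula for $\gamma-1$, its dual form on $P$ is $h/m$, where
\[
h(x,y)=\frac{|x|^2+|y|^2}{e}.
\]

The bilinear form of $h$ is integral on $P$, since $x\cdot x'+y\cdot y'\equiv d\,x\cdot x'\equiv0 \bmod e$. It is unimodular, since $P$ has index $e^4$ in $\Z^8$. We claim that it is odd. Let $e_1$ be the first basis vector of $\Z^4$. If $e$ is odd, then $h(0,e\,e_1)=e$ is odd. If $e$ is even, then $h(e_1,\alpha e_1)=d/e$ is odd, because $d$ is squarefree.

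The only odd positive definite unimodular lattice of rank $8$ is $\Z^8$. Hence $Q_p$ is equivalent to $m(x_1^2+\dots+x_8^2)$, and $I(Q_p)=8m/12\ge 8/12$. Lemma \ref{lem theta} gives $8\lambda(V)\ge8m_b/12$.
\end{proof}

\section{Rational curves on a singular base}

We return to the notation of Section \ref{subsec relative}. The aim is Theorem \ref{thm rational}, which bounds the rank of $T$ using a rational curve that may meet the singular locus of $B$.

\subsection{The degree of the Higgs field}

Put $W=T^{1,1}$ and $G=\operatorname{gr}^1_F\widetilde\cV$. The sequence \eqref{eq extension} gives
\[
0\longrightarrow E\longrightarrow G\longrightarrow W\otimes\cO_U\longrightarrow0 .
\]
Since $T$ is constant, the Higgs field on $G$ is a map
\[
\Theta\colon G\longrightarrow E^*\otimes\Omega_U .
\]
Its generic rank $\rho$ is at most $n^2$. Let $U_0\subset U$ be a dense open set on which both $\Theta$ and $\Theta|_E$ have constant rank.

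Let $R\subset B$ be an irreducible curve meeting $U_0$. Choose a finite map $\pi\colon C'\to R$ from a smooth connected projective curve on which the local monodromies are unipotent. The pullback of $\ker\Theta$ extends to a subbundle $\cK\subset\bar G$ on $C'$. Here $\ker\Theta$ is the kernel in all tangent directions of $B$, and not only in the direction of $R$. Set
\[
\cI=\bar G/\cK,\qquad d(R)=\frac{\deg\cI}{\deg\pi}.
\]
By (H1), $d(R)$ does not depend on $\pi$.

\begin{Lem}\label{lem ci}
If $C$ is a general complete intersection curve, then $d(C)\le\ff\cdot C$.
\end{Lem}

\begin{proof}
Let $D$ be the reduced divisorial part of $B\setminus U$. By (H1), applied on local covers branched along $D$, the Higgs field embeds $\cI$ into $\bar E^*\otimes\pi^*\Omega_B(\log D)$. Consider the subsheaf
\[
\mathcal A=\bar E^*\otimes\pi^*\Omega_B .
\]
Sections of $\bar E$ have at most logarithmic growth, so the estimate in Lemma \ref{lem basis} gives $\bar E\subset\pi^*T_B$. Hence $\mathcal A\subset\bar E^*\otimes\bar E^*$. As $\bar E$ is nef, every subsheaf of $\mathcal A$ has degree at most zero. Therefore
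\[
\deg\cI\le\operatorname{length}\bigl(\cI/(\cI\cap\mathcal A)\bigr).
\]

Take a point of $C'$ over a component $Z$ of $D$, with local coordinate $t$ such that $z=t^\nu$. Let $\Theta_0\colon\bar G\to\bar E^*$ be the coefficient of $dz/z$ in $\Theta$. Locally, $\cI/(\cI\cap\mathcal A)$ is the image of $\Theta_0$ in $\bar E^*/z\bar E^*$. It suffices to show that this image is generated by $c_Z$ elements, for then its length is at most $\nu c_Z$.

In cases (a) and (b) of Proposition \ref{prop local}, the map $\Theta_0$ is pulled back from the $z$-disc. Modulo $z$ it is induced by $N$. By Lemma \ref{lem relative}(3), $N$ has rank $c_Z$ on $\widetilde V$, as required.

In case (c), choose local bases of $\bar G$ and $\bar E^*$ consisting of eigenvectors for the deck group $\mu_\nu$. Each basis has exactly one vector that is not invariant. The matrix entries of $\Theta_0$ between invariant vectors are functions of $z$. Their values at $z=0$ are induced by $N$ on the generalized $1$-eigenspace of $\widetilde V$. That map is zero, by Lemma \ref{lem relative}(3) and because $NV_1=0$. So, modulo $z$, the matrix of $\Theta_0$ is supported in one row and one column. Its image is then generated by two elements.
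\end{proof}

\begin{Prop}\label{prop all curves}
For every irreducible curve $R\subset B$ meeting $U_0$, we have $d(R)\le\ff\cdot R$.
\end{Prop}

\begin{proof}
Take a connected finite \'etale cover of $U_0$ trivializing the reduction of $V$ modulo $3$. Compactify it to a generically finite morphism $\beta\colon Y\to B$, where $Y$ is smooth and projective with simple normal crossing boundary. The local monodromies on $Y$ are unipotent. After blowing up in the boundary, we may assume that $\ker\Theta$ extends to a subbundle of $\bar G$.

Let $M$ be the determinant of the quotient. The bundle $\bar G$ is nef, being an extension of a trivial bundle by $\bar E$. So $M$ is nef. If $R_Y$ is the closure of $\beta^{-1}(R\cap U_0)$, then
\[
M\cdot R_Y=\deg\beta\cdot d(R).
\]

A general complete intersection curve $C$ lies in the locus over which $\beta$ is finite and flat. The projection formula and Lemma \ref{lem ci} give $\beta_*M\cdot C\le\deg\beta\cdot(\ff\cdot C)$. Since $B$ is $\Q$-factorial of Picard number one, we conclude that
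\[
\beta_*M\cdot R\le\deg\beta\cdot(\ff\cdot R).
\]

It remains to prove $M\cdot R_Y\le\beta_*M\cdot R$. Both sides are linear in $M$, and $M$ is nef, so it is enough to do this with a very ample divisor $H$ in place of $M$. Choose $H$ general in its linear system. It meets $R_Y$ in finitely many points, all lying over $U_0$. The effective $\Q$-Cartier divisor $\beta_*H$ does not contain $R$. Its local intersection numbers with $R$ at points of $U_0$ add up to $H\cdot R_Y$, and the remaining ones are nonnegative.
\end{proof}

\subsection{Descent to the projective line}

\begin{Thm}\label{thm rational}
If $R\subset B$ is a rational curve meeting $U_0$, then
\[
\dim W\le 2n^2+2N(n)\,(\ff\cdot R).
\]
\end{Thm}

\begin{proof}
Choose a Galois cover $\pi\colon C'\to\PP^1$ of the normalization of $R$, with group $\Gamma$, on which the local monodromies are unipotent. If the period map of $f$ is constant, the monodromy group of $V$ is finite, and we also arrange that $V$ becomes constant on $C'$.

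Let $\cK_0=\cK\cap\bar E$, and let $\cK_1=\cK/\cK_0$ be the image of $\cK$ in $W\otimes\cO_{C'}$. Since $\deg\bar G=\deg\bar E$ and $\bar E$ is nef,
\begin{equation}\label{eq K1}
\rk\cK_1\ge\dim W-\rho,\qquad
\deg\cK_1=\deg(\bar E/\cK_0)-\deg\cI\ge-|\Gamma|\,d(R).
\end{equation}
Put
\[
\mathcal N=(\pi_*\cK_1)^\Gamma\subset W\otimes\cO_{\PP^1},\qquad W_0=H^0(\PP^1,\mathcal N)\subset W .
\]

\medskip
\textbf{Step 1: a lower bound for $\dim W_0$.}
The saturation of $\cK_1$ in $W\otimes\cO_{C'}$ is $\Gamma$-invariant. It is therefore $\pi^*\mathcal S$ for a subbundle $\mathcal S\subset W\otimes\cO_{\PP^1}$, and $\deg\mathcal S\le0$.

Work at a point of $C'$ where $\pi$ is given by $z=t^\nu$. Running the Smith normal form algorithm on bases of $\mu_\nu$-eigenvectors, we find a local basis $e_i$ of $\mathcal S$ such that the $t^{k_i}e_i$ form a basis of $\cK_1$. Put $o_i=k_i/\nu\geq 0$. Then the $z^{\lceil o_i\rceil}e_i$ form a basis of $\mathcal N$.

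The characters by which $\mu_\nu$ acts on the $t^{k_i}e_i$ occur in the fiber of $\bar G$. Thus $e^{2\pi\sqrt{-1}o_i}$ is $1$ or an eigenvalue of the local monodromy of $V$ on $\PP^1$. It has degree at most $2n$ over $\Q$, so its order is at most $N(n)$. Consequently $\lceil o_i\rceil\le N(n)\,o_i$. Summing over all $i$ and all points of $\PP^1$, we get
\[
-\deg\mathcal N=-\deg\mathcal S+\sum\lceil o_i\rceil
\le N(n)\Bigl(-\deg\mathcal S+\sum o_i\Bigr)
=-N(n)\,\frac{\deg\cK_1}{|\Gamma|}.
\]
Riemann--Roch on $\PP^1$, together with \eqref{eq K1} and Proposition \ref{prop all curves}, now gives
\begin{equation}\label{eq lower}
\dim W_0\ge\rk\mathcal N+\deg\mathcal N\ge\dim W-n^2-N(n)\,(\ff\cdot R).
\end{equation}

\medskip
\textbf{Step 2: an upper bound for $\dim W_0$.}
Let $C'^\circ=C'\setminus S$ be the preimage of $U_0$. By Lemma \ref{lem relative}(2), (H2) and strictness, the connecting map of the Higgs complexes
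\[
\delta\colon W\longrightarrow\mathbb H^1\bigl(C',\ \bar E\to\bar E^*\otimes\Omega_{C'}(\log S)\bigr)
\]
is injective. By Theorem \ref{thm known}(3) there are two cases.

Suppose that the period map is generically finite. Closedness of $\iota$ gives the symmetry $\Theta_v(\iota v')=\Theta_{v'}(\iota v)$ of Donagi and Markman \cite{DM96}. So $\iota$ identifies the kernel of the differential of the period map with $\ker(\Theta|_E)$. Hence $\cK_0=0$. Every $\alpha\in W_0$ then lifts to a global section of $\cK$. This section is killed by the Higgs field, so $\delta(\alpha)=0$. Thus $W_0=0$.

Suppose that the period map is constant. Then $V$ is constant on $C'$, and $\delta$ embeds $T$ as a Hodge structure in $H^1(C',\Q)\otimes V$. In particular,
\[
W\subset\bigl(H^{0,1}(C')\otimes V^{1,0}\bigr)\oplus\bigl(H^{1,0}(C')\otimes V^{0,1}\bigr).
\]
In this case $\Theta$ factors through $W\otimes\cO$. The second component of $\delta(\alpha)$ is the restriction of $\Theta(\alpha)$ to the tangent direction of $C'$, which vanishes for $\alpha\in W_0$. So $W_0$ lies in the first summand, and its complex conjugate lies in the second. Hence $W_0\cap\overline{W_0}=0$.

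In both cases $\dim W_0\le\frac12\dim W$. Combining this with \eqref{eq lower} proves the theorem.
\end{proof}

\section{Proof of main results}

\begin{proof}[Proof of Theorem \ref{thm conductor}]
Let $C$ be a general complete intersection curve, with $m_b$ points of type (b) and $m_c$ points of type (c). By Proposition \ref{prop local}, Proposition \ref{prop twelve} and Corollary \ref{cor degree},
\[
\ff\cdot C=m_b+2m_c\le12\Bigl(\lambda(V|_C)+\frac{m_c}6\Bigr)\le-12\,K_B\cdot C .
\]
As $B$ is $\Q$-factorial of Picard number one, $-12K_B-\ff$ is nef.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm main}]
We may assume $b_2\ge5$. By Lemma \ref{lem deform}, we may further assume that $X$ is projective of Picard number $2$. Then $\dim T=b_2-2$ and $\dim W=b_2-4$.

(1) By Theorem \ref{thm known}(2), $B\simeq\PP^n$. Let $C$ be a general line, and let $j\colon C^\circ=C\cap U\hookrightarrow C$. Since $T$ is pure of weight $2$, Lemma \ref{lem relative}(2) and (H2) give an injection
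\[
T\hookrightarrow H^1(C,j_*V).
\]

The local system $V$ has no invariants on $U$, by the global invariant cycle theorem and the vanishing of $H^1(X,\Q)$. The map $\pi_1(C^\circ)\to\pi_1(U)$ is surjective by Zariski's theorem. So $H^0(C,j_*V)=0$, and $H^2(C,j_*V)=0$ by duality. The Euler characteristic of $j_*V$ on $\PP^1$ is $2\rk V-\deg\ff$. Theorem \ref{thm conductor} now gives
\[
b_2-2\le\dim H^1(C,j_*V)=\deg\ff-4n\le12(n+1)-4n=8n+12 .
\]

(2) A general complete intersection curve lies in $B_{\rm reg}$, and $-K_B$ is ample. By the bend-and-break theorem of Miyaoka and Mori \cite[Theorem 5]{MM86}, every point of this curve lies on a rational curve $R$ with $-K_B\cdot R\le2n$. Choose the point in $U_0$. Theorem \ref{thm conductor} gives $\ff\cdot R\le24n$, and Theorem \ref{thm rational} gives
\[
b_2-4\le2n^2+48\,nN(n).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor all}]
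We may assume $b_2\ge6$. The reduction to the fibered case is standard, and we recall it. By \cite{AV17}, there is a constant $A$ with the following property: on every deformation of $X$, the K\"ahler cone is cut out of the positive cone by integral $(1,1)$-classes $x$ with $-A\le q(x)<0$.

By Meyer's theorem, $H^2(X,\Z)$ contains a primitive isotropic class $L$. Let $p>A$ be an odd prime not dividing the discriminant of $q$. Modulo $p$, the space $L^\perp/L$ has dimension at least $3$, so it contains a nonzero isotropic vector. We can therefore choose an integral class $H$, independent of $L$ modulo $p$, such that
\[
q(H)\equiv q(H,L)\equiv0 \bmod p,\qquad q(H,L)\ne0 .
\]
The lattice $\Z L+\Z H$ has index prime to $p$ in its saturation $P$. Hence $P$ has signature $(1,1)$, and all values of $q$ on $P$ are divisible by $p$.

By surjectivity of the period map and the projectivity criterion \cite{Huy99}, $X$ has a projective deformation $X'$ with N\'eron--Severi lattice $P$. Its nef cone is the closure of its positive cone, so $L$ or $-L$ is nef. By Conjecture \ref{conj} this class is semiample. It is nonzero and has top self-intersection zero, so it defines a fiber space structure of $X'$ with positive-dimensional base. Theorem \ref{thm main}(2) applies to $X'$, and $b_2(X')=b_2(X)$.
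\end{proof}

\end{document}
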